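# Quantum–classical correspondence at the decoherence scale $D\approx h^2$ in negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lindblad evolution with momentum diffusion $D$ is known to follow Fokker–Planck evolution beyond the Ehrenfest time when $D\gg h^{4/3}$. This exponent is optimal for general Hamiltonians. Heuristic arguments from the 1990s predict that $D\gg h^2$ suffices for chaotic systems. We prove this prediction, up to a factor $\log\log(1/h)$, for the geodesic flow on every closed negatively curved manifold. The correspondence holds for smooth observables, uniformly for all times.

## 1. Introduction

### 1.1 The problem and previous results

A particle whose position is monitored by an environment obeys a Lindblad equation. Its classical counterpart is a Fokker–Planck equation with momentum diffusion $D$ [ZP]. How large must $D$ be for the two to agree beyond the Ehrenfest time, which is of order $\log(1/h)$?

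Kolovsky [Ko] and Zurek [Zu] argued heuristically that $D\gg h^2$ suffices. The best rigorous results are the following.

- Hernández, Ranard and Riedel [HRR1] bound the discrepancy of expectation values on $\mathbb R^n$ by $Ct(h^2D^{-3/2}+h^{1/2})$. This requires $D\gg h^{4/3}$ and reaches polynomial times.
- Galkowski and Zworski [GZ] obtain the same threshold in Hilbert–Schmidt norm. Li [Li] treats the trace norm for $D\gtrsim h$. Smith [Sm] extends both results to diffusion in momentum alone.
- Hernández, Ranard and Riedel [HRR2] construct a Hamiltonian for which correspondence fails when $D\ll h^{4/3}/\log(1/h)$, even for a coherent state and a fixed smooth observable. They point out that their example is not chaotic in the usual sense, and leave chaotic systems open.
- Fannjiang, Nonnenmacher and Wołowski [FNW] match quantum and classical relaxation times at noise variance $Ch^2$ for *linear* torus maps, where Egorov's theorem is exact. For nonlinear Anosov maps they need polynomially larger noise.

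### 1.2 New results

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$ and nonpositive sectional curvature. Identify $TM$ with $T^*M$. Let $\phi_t$ be the geodesic flow, $X$ its generator, and $H=-h^2\Delta/2$. Fix a smooth isometric embedding $F=(F_j)$ of $M$ in a Euclidean space. Quantum and classical observables evolve by the semigroups generated by

$$\mathcal LA=\frac ih[H,A]-\frac{D}{2h^2}\sum_j[F_j,[F_j,A]],\qquad Q=X+\frac D2\Delta_\xi .$$

The semigroup $e^{t\mathcal L}$ contracts the operator norm. The semigroup $e^{tQ}$ preserves positivity and contracts every $L^p$ norm.

We use the balanced geodesic Weyl quantization of Dereziński, Latosiński and Siemssen [DLS]. Its kernel with respect to Riemannian volume is

$$\operatorname{Op}(q)(y,y')=\chi(|u|)\,V(y,y')^{1/2}\int_{T_zM}q(z,\xi)e^{-iu\cdot\xi/h}\frac{d\xi}{(2\pi h)^n},\tag{1.1}$$

where $y=\exp_z(-u/2)$ and $y'=\exp_z(u/2)$. Here $V$ is the Van Vleck–Morette determinant. The cutoff $\chi\in C_c^\infty((-r_0,r_0))$ equals $1$ near $0$, and $20r_0<\min(1,\operatorname{inj}M)$.

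Call a pair $(\rho,f)$ **admissible** if $\rho$ is a density matrix, $f\in C^\infty(T^*M)$ is supported in $\{|\xi|\le R\}$, and, with $\rho_f=(2\pi h)^n\operatorname{Op}(f)$,

$$\|\nabla^kf\|_{L^1}\le C_kh^{-k/2}\quad(k\ge0),\qquad \|\rho-\rho_f\|_{\rm tr}\le C\sqrt h .$$

Coherent states of bounded energy, paired with their Wigner functions, are admissible. So are all their mixtures (see §2).

Fix $\delta\in(0,1)$. Throughout, $h$ is small and

$$h^2\le D\le h^{1+\delta},\qquad \gamma=D/h^2,\qquad \eta=h+e^{-\gamma}.$$

For $\delta<1/3$ this range contains the whole window between the two thresholds. Positive constants $c,C,C_0$ may depend on $M,F,\chi,\delta$, the observable and the admissibility constants. They do not depend on $h,D,t$.

**Theorem 1.** Let $a\in C_c^\infty(T^*M)$ and let $(\rho,f)$ be admissible. For $0\le t\le\eta^{-c}$,

$$\Big|\operatorname{Tr}\big(\rho\,e^{t\mathcal L}\operatorname{Op}(a)\big)-\int f\,e^{tQ}a\Big|\le C\eta^c.\tag{1.2}$$

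In this range both terms are within $C\eta^c$ of $\int f\,(a\circ\phi_t)$.

**Theorem 2.** Suppose that the curvature is negative, that $a\in C_c^\infty(T^*M\setminus0)$, and that

$$D\ge C_0h^2\log\log(1/h).$$

Then (1.2) holds for **all** $t\ge0$.

Let $\bar a_0(E)$ be the mean of $a$ over the energy shell $\{|\xi|^2=2E\}$. Define $\bar a_\tau$ by the Euclidean heat flow: $\bar a_\tau(|\xi|^2/2)=e^{\tau\Delta_\xi/2}\bar a_0(|\xi|^2/2)$.

**Theorem 3.** Under the hypotheses of Theorem 2, for all $t\ge C\log(1/h)$,

$$\|e^{t\mathcal L}\operatorname{Op}(a)-\bar a_{Dt}(H)\|_{L^2\to L^2}\le C\eta^c .$$

Thus every initial state equidistributes on energy shells in logarithmic time.

In particular, for $D=h^p$ with any $1<p<2$, the discrepancy in negative curvature is $O(h^c)$ for all time. For these systems this lowers the threshold from $h^{4/3}$ and removes the restriction on time.

The exponent $2$ in Theorem 3 is optimal. If $D=o(h^2/\log(1/h))$, the dissipator changes the evolution by $o(1)$ over logarithmic times, and unitary conjugation preserves norms. The conclusion then fails for every $a\ne0$ with $\bar a_0=0$.

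The earlier positive results allow more general Hamiltonians and finer observables. We treat fixed smooth observables, which is the sense in which correspondence fails in [HRR2]. We do not know whether the factor $\log\log(1/h)$ can be removed.

### 1.3 Method

The key idea of [DLS] is to describe a kernel by geodesic midpoints and chords, weighted by $V^{1/2}$. The weight cancels Jacobians exactly, and the midpoint cancels even Taylor terms. We use both cancellations on the universal cover, at distances growing with time. The first absorbs the exponential volume growth. The second reduces the quantum phase to the classical one, up to a cubic error with polynomial bounds in time. Decoherence is needed only to return from the cover to $M$, and for this a slowly growing $\gamma$ suffices.

We also draw on the following ideas:

- the damping of pairs of Van Vleck paths, which is Kolovsky's heuristic [Ko];
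- parametrices on the cover, due to Bérard [Be] and used for long-time propagation by Schubert [Sc];
- Vaníček's treatment of perturbations as phases along unperturbed paths [Va];
- Margulis's thickening argument, in §6;
- Villani's hypocoercive norm [Vi] and the enhanced dissipation argument of [CKRZ], in §7.

## 2. Preliminaries

Let $\tilde M$ be the universal cover. We lift functions to it without changing notation. Let $\Gamma_{y,x}:[0,1]\to\tilde M$ be the geodesic from $y$ to $x$, and put $\sigma=d(x,y)^2/2$. The function $V(x,y)$ is the Jacobian of $x\mapsto\exp_y^{-1}x$. It is symmetric and equals $1$ on the diagonal. With derivatives taken in $x$,

$$|\nabla\sigma|^2=2\sigma,\qquad \nabla\sigma\cdot\nabla\log V=n-\Delta\sigma.\tag{2.1}$$

We use two changes of variables, the second from [DLS, §2]:

$$V(x,y)\,dx=t^nd\xi\quad(x=\exp_yt\xi),\qquad V(y,y')\,dy\,dy'=dz\,du.\tag{2.2}$$

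The second identity and Fourier inversion in each fibre give

$$\operatorname{Tr}(\rho_f\operatorname{Op}(q))=\int fq+O(h),\tag{2.3}$$

with a constant controlled by a Schwartz seminorm of $q$.

To check that coherent states are admissible, take $\psi=C_h\chi_0(w)e^{i\xi_0\cdot w/h-|w|^2/2h}$ in normal coordinates $w$, with $\chi_0$ a cutoff of small support. Inverting (1.1) gives the Wigner function

$$f(z,\xi)=(2\pi h)^{-n}\int e^{iu\cdot\xi/h}V(y,y')^{-1/2}\psi(y)\overline{\psi(y')}\,du .$$

In these coordinates $y'-y=u+O(|u|^3)$. Hence $h^nf$ is bounded in Schwartz space as a function of $(z,\xi-\xi_0)/\sqrt h$. Cutting off large $\xi$ costs $O(h^\infty)$. Mixtures are admissible by convexity.

### Standard inputs

**(S1) Semiclassical calculus** [Zw, Chapters 4 and 14]. We use the usual norm, product and commutator estimates, with constants controlled by finitely many symbol seminorms. For Schwartz $\theta$, the operator $\theta(H)$ is pseudodifferential and equals $\operatorname{Op}(\theta(|\xi|^2/2))+O(h)$. These facts also hold on $\tilde M$, which has bounded geometry. By Duhamel's formula, on either space,

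$$e^{t\mathcal L}\operatorname{Op}(a)=\operatorname{Op}(a\circ\phi_t)+O(h)\qquad(0\le t\le1).\tag{2.4}$$

**(S2) The short-time Van Vleck formula.** Put

$$k_s(x,y)=(2\pi ihs)^{-n/2}V(x,y)^{1/2}e^{i\sigma(x,y)/hs}.$$

For $\theta\in C_c^\infty(\mathbb R)$ and $h\le s\le1$, the operator with kernel $k_s\,\theta(\sigma/s^2)$ differs from $e^{-isH/h}\theta(H)$ by $O(h/s)$ on $L^2(\tilde M)$.

For $s=1$ this is the leading WKB approximation in the absence of conjugate points (see [Zw, Chapter 10] and [Be]). Its constant depends only on $\theta$ and on bounds for the curvature and its derivatives. The case $s<1$ is the same statement for the metric rescaled by $s^{-2}$ and Planck constant $h/s$.

**(S3) Exponential mixing** [Liv]. In negative curvature, if $g_1,g_2$ are Lipschitz on $S^*M$ and $\int g_1=0$, then

$$\Big|\int(g_1\circ\phi_t)\,g_2\Big|\le Ce^{-ct}\|g_1\|_{\rm Lip}\|g_2\|_{\rm Lip}.$$

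The Lipschitz norm includes the supremum. Mollifying at scale $e^{-c't}$, with $c'$ small, gives the same estimate with $H^1$ norms and a smaller $c$.

### Polynomial bounds

**Lemma 4.** Each covariant derivative in $(x,y)$ of $\sigma$, $\log V$, $\Gamma_{y,x}(\lambda)$ and $\dot\Gamma_{y,x}(\lambda)$ is bounded by $C(1+d(x,y))^m$. The exponent $m$ depends only on the order of the derivative.

*Proof.* Use normal coordinates near the endpoints, and let $J(\lambda)$ be a $k$-th covariant derivative of $\Gamma$ with respect to them. Differentiating the geodesic equation gives

$$\nabla_\lambda^2J+\mathsf R(J,\dot\Gamma)\dot\Gamma=E.$$

Here $E$ is a sum of contractions of the curvature $\mathsf R$ and its derivatives with $\dot\Gamma$, fields of order less than $k$, and their first $\lambda$-derivatives. By induction, $E$ is polynomially bounded.

Nonpositive curvature gives $|J|''\ge-|E|$ in the sense of distributions. The endpoint values of $J$ are bounded, so $\sup|J|\le C+\sup|E|$. The equation then bounds $\nabla_\lambda^2J$, and hence $\nabla_\lambda J$. This closes the induction.

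Finally, $\sigma=|\dot\Gamma|^2/2$, and (2.1) gives

$$\log V(x,y)=\int_0^1(n-\Delta\sigma)(\Gamma_{y,x}(\lambda),y)\,\frac{d\lambda}\lambda .$$

The numerator vanishes identically at $\lambda=0$, so we may differentiate under the integral and apply the bounds already proved. ∎

### Conventions

Put

$$\varepsilon=\sqrt{\gamma h}\in[h^{1/2},h^{\delta/2}],\qquad s_0=\sqrt{h/\gamma},$$

so that $h/s_0=\gamma s_0=\varepsilon$.

The estimates of §§3–5 concern times $t\le h^{-\nu}$. The letter $P$ denotes a quantity $Ch^{-m\nu}$, where $m$ depends only on $n$ and may change from line to line. Only finitely many such quantities occur. We fix $\nu>0$ so small that all of them are $O(h^{-\delta/8})$.

A path $W$ in the target space of $F$ is **good** if $\sup_{s\le t}|W_s|\le h^{-\nu}$. A Brownian path is good with probability $1-O(h^\infty)$.

Fix a closed ball $Y\subset\tilde M$ containing the unit neighbourhood of a fundamental domain.

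## 3. A long-time parametrix on the cover

Let $W$ be a right-continuous step path vanishing on $[0,s_0]$. Define the unitary $U_s^W$ on $L^2(\tilde M)$ as follows. Between jumps it is the Schrödinger evolution of $H$. At a jump $\delta W$ it multiplies by $e^{-i\sqrt\gamma F\cdot\delta W}$. Set

$$\begin{aligned}\Theta_s^W(x,y)&=-\sqrt\gamma\int_0^sF(\Gamma_{y,x}(r/s))\cdot dW_r\\&=-\sqrt\gamma\Big(F(x)\cdot W_s-\int_0^1W_{s\lambda}\cdot\partial_\lambda F(\Gamma_{y,x}(\lambda))\,d\lambda\Big).\end{aligned}\tag{3.1}$$

The second expression also defines $\Theta^W_s$ for continuous paths, and it is continuous in $W$ for the uniform norm. If $W$ is good and $d(x,y)\le C(1+t)$, Lemma 4 bounds $\Theta_s^W$ and its derivatives by $P\sqrt\gamma$.

For an amplitude $b(x,y)$, let $T_s^W[b]$ be the operator with kernel

$$k_s(x,y)\,e^{i\Theta_s^W(x,y)}\,b(x,y)\,1_Y(y).$$

For a symbol $q$, put $q^\sharp(x,y)=q(x,s^{-1}\nabla_x\sigma)$. Thus $q^\sharp(\exp_ys\xi,y)=q(\phi_s(y,\xi))$. For $\theta\in C_c^\infty(\mathbb R)$, put $\theta^\sharp=\theta(\sigma/s^2)$. By (2.2),

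$$\|T_s^W[\theta^\sharp]\|_{\rm HS}\le Ch^{-n/2}\quad\text{for all }s\text{ and }W.\tag{3.2}$$

**Lemma 5.** Let $\varsigma=\min(s,1)$ and $\theta_1\in C_c^\infty(\mathbb R)$. Suppose that $\theta_1^\sharp=1$ on $\operatorname{supp}b$, and that $|(\varsigma\partial_y)^\alpha b|\le1$ for $|\alpha|\le n+1$ and $d(y,Y)\le1$. Then $\|T_s^W[b]\|\le C\|T_s^W[\theta_1^\sharp]\|$.

*Proof.* Cut $Y$ into pieces $Y_i$ by a coordinate grid of mesh $c\varsigma$. Multiply $b$ by a cutoff in $y$ adapted to $Y_i$ and expand in a Fourier series. On $Y_i$ this gives

$$b=\sum_kb_k(x)e_k(y),\qquad |e_k|=1,\qquad \sum_k\|b_k\|_\infty\le C.$$

Hence $T^W_s[b]1_{Y_i}=\sum_kb_kT_s^W[\theta_1^\sharp]1_{Y_i}e_k$ satisfies the required bound.

If $s\ge1$, the number of pieces is bounded. If $s<1$, the kernel is supported in $d(x,y)\le Cs$, so the outputs of the pieces have supports of bounded overlap. ∎

**Proposition 6.** For $\theta\in C_c^\infty(\mathbb R)$, a good step path $W$, and $s_0\le s\le t$,

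$$\|U_s^W\theta(H)1_Y-T_s^W[\theta^\sharp]\|\le P\varepsilon .$$

Consequently $\|T_s^W[\theta^\sharp]\|\le C$. This last bound also holds for good continuous paths vanishing on $[0,s_0]$.

*Proof.* Choose cutoffs $\theta_0=\theta,\theta_1,\dots,\theta_l$, each equal to $1$ near the support of the previous one. Put $N_j=\sup_{s_0\le s\le t}\|T_s^W[\theta_j^\sharp]\|$. By (2.1),

$$(ih\partial_s-H)(k_sb)=k_s\Big[ih(\partial_s+s^{-1}\nabla\sigma\cdot\nabla)b+\frac{h^2}2V^{-1/2}\Delta(V^{1/2}b)\Big].$$

Take $b=e^{i\Theta}\theta_j^\sharp$. Between jumps it depends on $(s,x)$ only through $s^{-1}\exp_y^{-1}x$, so the first term vanishes. Therefore

$$(ih\partial_s-H)T_s^W[\theta_j^\sharp]=\tfrac12h^2T_s^W[r_j],\qquad r_j=V^{-1/2}e^{-i\Theta}\Delta(V^{1/2}e^{i\Theta}\theta_j^\sharp).$$

At a jump, $T^W_s$ and $U^W_s$ acquire the same factor.

The amplitude $r_j$ involves $V$ and $\Theta$ only through derivatives of $\log V$ and $\Theta$, and is at most quadratic in them. Each derivative of $\theta_j^\sharp$ costs at most $P\varsigma^{-1}$. Thus

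$$|(\varsigma\partial_y)^\alpha r_j|\le P(\gamma+\varsigma^{-2})\qquad(|\alpha|\le n+1).$$

Use (S2) at time $s_0$, then Duhamel's formula and Lemma 5:

$$\begin{aligned}\|U_s^W\theta_j(H)1_Y-T_s^W[\theta_j^\sharp]\|&\le C\varepsilon+PN_{j+1}\int_{s_0}^th(\gamma+\varsigma^{-2})\,ds\\&\le C\varepsilon+P\varepsilon N_{j+1}.\end{aligned}\tag{3.3}$$

Unitarity now gives $N_j\le C+Ch^{\delta/4}N_{j+1}$, and (3.2) gives $N_l\le Ch^{-n/2}$. Taking $l\ge1+2n/\delta$ yields $N_1\le C$. The claim is then (3.3) with $j=0$. Continuous paths follow by uniform approximation. ∎

From now on $T^W=T_t^W$ with $t\ge1$.

**Lemma 7.** Let $W$ be a good step or continuous path vanishing on $[0,s_0]$. Let $q$ be supported in $\{|\xi|\le C\}$, with derivatives up to a sufficiently large order, depending on $n$, bounded by $P$. Then

$$\|\operatorname{Op}(q)T^W[\theta^\sharp]-T^W[q^\sharp\theta^\sharp]\|\le Ph\sqrt\gamma .$$

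*Proof.* By (1.1), we can write $\operatorname{Op}(q)\psi(x)=\int\hat q_h(x,v)\psi(\exp_xhv)\,dv$, where

$$\hat q_h(x,v)=(2\pi)^{-n}\int q(x,\xi)e^{-iv\cdot\xi}d\xi+O(Ph\langle v\rangle^{-N}).$$

Here $N$ is a large fixed number. By Schur's test, the region $|v|>h^{-1/2}$ contributes an operator of norm at most $Ph$.

On the remaining region put $x'=\exp_xhv$. Lemma 4 bounds $V(x',y)/V(x,y)$, and Taylor's formula gives

$$\frac{(k_te^{i\Theta}\theta^\sharp)(x',y)}{(k_te^{i\Theta})(x,y)}=e^{iv\cdot\nabla\sigma/t}\theta^\sharp(x,y)+O(Ph\sqrt\gamma\langle v\rangle^m).$$

The same error bound holds for $n+1$ derivatives in $y$. Integrating in $v$ produces the amplitude $q^\sharp\theta^\sharp+O(Ph\sqrt\gamma)$. The error is supported within distance $\sqrt h$ of $\operatorname{supp}\theta^\sharp$. Apply Lemma 5 and Proposition 6. ∎

Write $A_t$ and $\tilde A_t$ for $e^{t\mathcal L}\operatorname{Op}(a)$ on $M$ and $\tilde M$ respectively. Fix a real $\theta\in C_c^\infty(\mathbb R)$ equal to $1$ near the energies of $\operatorname{supp}a$.

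Since $[F_j,\theta(H)]=O(h)$, the map $B\mapsto\theta(H)B\theta(H)$ commutes with $\mathcal L$ up to $O(\gamma h)\|B\|$. Hence

$$\tilde A_t=\theta(H)\tilde A_t\theta(H)+O(h+t\gamma h).\tag{3.4}$$

**Proposition 8.** Let $W$ be Brownian motion started at time $s_0$. For $1\le t\le h^{-\nu}$,

$$1_Y\tilde A_t1_Y=\mathbb E\,T^W[\theta^\sharp]^*T^W[a^\sharp]+O(P\varepsilon).\tag{3.5}$$

On $Y\times Y$ the expectation has kernel

$$\mathcal K_t(y,y')=\int\overline{k_t(x,y)}\,k_t(x,y')\,\theta^\sharp(x,y)\,a^\sharp(x,y')\,\Omega_t(x,y,y')\,dx,\tag{3.6}$$

where

$$\Omega_\tau=\exp\Big(-\frac\gamma2\int_{s_0}^\tau|F(\Gamma_{y,x}(s/t))-F(\Gamma_{y',x}(s/t))|^2ds\Big).$$

*Proof.* The dissipator has norm $O(\gamma)$. Switching it off during $[0,s_0]$ therefore costs $O(\varepsilon)$.

The semigroup of the dissipator multiplies kernels by $e^{-\gamma\tau|F(y)-F(y')|^2/2}$. This is the average of conjugation by $e^{-i\sqrt\gamma F\cdot\delta W}$, where $\delta W$ is Gaussian with variance $\tau$. By the Trotter formula on trace-class operators, the modified $\tilde A_t$ is a weak limit of the averages $\mathbb E\,(U_t^{W'})^*\operatorname{Op}(a)U_t^{W'}$. Here $W'$ runs through step approximations of $W$.

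Insert $\theta(H)$ on both sides using (3.4). For good paths apply Proposition 6 and Lemma 7. Bad paths contribute $O(h^\infty)$ by (3.2). Passing to the limit gives (3.5), and Gaussian integration gives (3.6). ∎

## 4. Returning to the compact manifold

Write $\mathsf e(t)$ for a quantity of the form $P\varepsilon+C(1+t)^me^{-c\gamma}$.

**Lemma 9.** Let $Y_1,Y_2\subset Y$ be fixed compact sets with disjoint projections to $M$. Then $\|1_{Y_1}\tilde A_t1_{Y_2}\|\le\mathsf e(t)$.

*Proof.* For $t\le1$ use (2.4). Suppose $t\ge1$. The curves in (3.6) have bounded speed, and $F$ is injective on $M$. So there is a fixed $\tau\in(0,1)$ such that their $F$-images stay a fixed distance apart for $s\le\tau$, whenever $(y,y')$ is near $Y_1\times Y_2$.

By Lemma 4, $\Omega_\tau$ and its $(y,y')$-derivatives of order at most $2n+1$ are therefore bounded there by

$$C(\gamma t)^me^{-2c\gamma}\le Ct^me^{-c\gamma}.$$

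Expand in a Fourier series as in Lemma 5. For $x$ in the support of the integrand and $(y,y')\in Y_1\times Y_2$,

$$\Omega_\tau=\sum_{k,k'}\omega_{kk'}(x)e_k(y)e_{k'}(y'),\qquad\sum_{k,k'}\|\omega_{kk'}\|_\infty\le Ct^me^{-c\gamma}.$$

In (3.5), average first over the increments before time $\tau$. With $W'_s=W_s-W_{\min(s,\tau)}$, the main term becomes

$$\sum_{k,k'}\mathbb E\;1_{Y_1}e_k\,T^{W'}[\theta^\sharp]^*\,\omega_{kk'}\,T^{W'}[a^\sharp]\,e_{k'}1_{Y_2}.$$

For good $W'$, both operators $T^{W'}$ are bounded, by Proposition 6 and Lemma 7. Bad paths again contribute $O(h^\infty)$. ∎

Choose a finite partition of unity $\chi_j$ on $M$ with $\operatorname{supp}\chi_j\subset B(x_j,r_0)$. Choose $\chi_j'\in C_c^\infty(B(x_j,5r_0))$ equal to $1$ on $B(x_j,4r_0)$. For an operator $B$ on $\tilde M$ that commutes with deck transformations, define an operator on $M$ by

$$\Phi(B)=\sum_j\chi_jB\chi_j',$$

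identifying each ball with one of its lifts. This preserves the kernel on $\{d\le r_0\}$, and $\|\Phi(B)\|\le C\|1_YB1_Y\|$.

**Proposition 10.** $\|A_t-\Phi(\tilde A_t)\|\le\mathsf e(t)$ for $0\le t\le h^{-\nu}$.

*Proof.* The map $\Phi$ commutes with the dissipator. Moreover,

$$[H,\Phi(B)]-\Phi([H,B])=\sum_j\chi_jB[H,\chi_j']+\sum_{j,k}[H,\chi_j]\chi_kB(\chi_j'-\chi_k').$$

Here we used $\sum_j[H,\chi_j]=0$. Only pairs for which the supports of $\chi_j$ and $\chi_k$ meet contribute to the last sum.

In every term, the factors to the left and right of $B$ have disjoint supports in one embedded ball. Also, $\theta(H)[H,\chi_j]$ and $[H,\chi_j']\theta(H)$ are $O(h)$. Lemma 9 therefore shows that $B_t=\theta(H)\Phi(\tilde A_t)\theta(H)$ satisfies, weakly,

$$\partial_tB_t=\mathcal LB_t+O(\gamma h+\mathsf e(t)),\qquad B_0=\operatorname{Op}(a)+O(h).$$

Duhamel's formula gives $\|A_t-B_t\|\le\mathsf e(t)$.

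By (S1), $\theta(H)$ can be moved through $\chi_j$ and $\chi_j'$ to the cover at cost $O(h)$. Then (3.4) gives $B_t=\Phi(\tilde A_t)+O(P\varepsilon)$. ∎

## 5. Proof of Theorem 1

We compare both evolutions with the geodesic flow.

**Proposition 11.** For $0\le t\le h^{-\nu}$, we have $|\operatorname{Tr}(\rho A_t)-\int f\,(a\circ\phi_t)|\le\mathsf e(t)$.

*Proof.* For $t\le1$ use (2.3) and (2.4). For $t\ge1$, Propositions 8 and 10 reduce the claim to evaluating

$$I=\iint\rho_f(y',y)\,\mathcal K_t(y,y')\,dy\,dy'.$$

Use the midpoint variables $(z,u)$, and put $x=\exp_zt\xi$ in (3.6). The function $\sigma(x,y')-\sigma(x,y)$ is odd in $u$. Hence

$$t^{-1}\big(\sigma(x,y')-\sigma(x,y)\big)=-u\cdot\xi+\mathcal R,$$

where $\mathcal R$ vanishes to third order at $u=0$ and has $u$-derivatives bounded by $P$. By (2.2),

$$I=(2\pi h)^{-n}\int e^{iu\cdot(\xi'-\xi)/h}f(z,\xi')\,\mathcal A(z,\xi,u)\,du\,d\xi\,d\xi'\,dz,$$

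where

$$\mathcal A=\chi(|u|)\frac{V(x,y)^{1/2}V(x,y')^{1/2}}{V(x,z)V(y,y')^{1/2}}\,e^{i\mathcal R/h}\,\Omega_t\,\theta^\sharp(x,y)\,a^\sharp(x,y').$$

At $u=0$ this equals $a(\phi_t(z,\xi))$. Replacing $\mathcal A$ by that value gives exactly $\int f\,(a\circ\phi_t)$. It remains to estimate the error.

Put $u=\sqrt h\,v$ and $f_N=(1-h\Delta_\xi)^Nf$. Then $\|f_N\|_{L^1}\le C_N$. Integration by parts in $\xi'$ replaces $f$ by $\langle v\rangle^{-2N}f_N$. Also, $\int|\mathcal A|\,d\xi\le C$ by Cauchy–Schwarz and (2.2). So, for a large fixed $N$, we may cut off smoothly to $|u|\le h^{1/4}$ with error $O(h)$.

On that region, Lemma 4 gives

$$|\partial_v^\alpha(\mathcal A-\mathcal A|_{u=0})|\le P\varepsilon\langle v\rangle^m\qquad(|\alpha|\le n+1).$$

Indeed, $\mathcal R/h=O(P\sqrt h\langle v\rangle^3)$, and $-\log\Omega_t$ is nonnegative and $O(P\gamma h\langle v\rangle^2)$. The other factors vary by $O(P\sqrt h\langle v\rangle)$. The $v$-derivatives of these quantities satisfy the same bounds.

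Integrating by parts $n+1$ times in $v$ bounds the error by

$$P\varepsilon\,h^{-n/2}\int\big\langle(\xi-\xi')/\sqrt h\big\rangle^{-n-1}|f_N(z,\xi')|\,d\xi\,d\xi'\,dz\le P\varepsilon .\qquad∎$$

**Proposition 12.** For $0\le t\le h^{-\nu}$, we have $|\int f\,(e^{tQ}a-a\circ\phi_t)|\le P\varepsilon$.

*Proof.* Since $F$ is isometric, $Q$ generates the process

$$\dot x=\xi,\qquad \nabla\xi=-\sqrt D\,\nabla F\cdot dW,$$

where $W$ is standard Brownian motion. Put $N_s=\sqrt D\,W_s\cdot\nabla F$ and $p=\xi+N_s(x)$. The equations become

$$\dot x=p-N_s,\qquad\nabla_sp=\nabla_{\dot x}N_s.\tag{5.1}$$

Fix a good path, and write $\approx$ for equality up to $O(P\sqrt D)$. Start at $(y,\xi)$ on the cover, with $|\xi|\le R+1$. Gronwall's inequality gives $|p|\le C$ up to time $t$. For $s\le1$, the flow is $O(P\sqrt D)$-close in $C^1$ to the geodesic flow. This settles the case $t\le1$.

For $s\ge1$ define

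$$\mathsf v=s^{-1}\nabla\sigma(\cdot,y),\qquad S=\nabla\mathsf v\ge0,\qquad\Psi_s(\xi)=s^{-1}\exp_y^{-1}x_s .$$

We claim that

$$p_s\approx\mathsf v(x_s),\qquad\Psi_s(\xi)\approx\xi,\qquad\det d\Psi_s\approx1.\tag{5.2}$$

These relations hold at $s=1$.

Since $\partial_s\mathsf v+\nabla_{\mathsf v}\mathsf v=0$, the vector $e=p-\mathsf v$ satisfies

$$\nabla_se=-Se+SN_s+\nabla_{\dot x}N_s\approx-Se .$$

As $S\ge0$, we get $e\approx0$. The map $s^{-1}\exp_y^{-1}$ is annihilated by $\partial_s+\mathsf v$, and $\exp_y^{-1}$ is $1$-Lipschitz. Hence $\partial_s\Psi_s\approx0$. This proves the first two relations.

For the third, let $J=\partial_\xi x_s$, and define $Z$ by $\nabla_\xi p_s=ZJ$. At $s=1$, $J$ is invertible and $E=Z-S\approx0$. As long as $|E|\le1$, differentiation of (5.1) and of the equation for $\mathsf v$ gives

$$\nabla_sJ=(Z-\nabla N_s)J,\qquad\nabla_sZ+Z^2\approx-\mathsf R(\cdot,\mathsf v)\mathsf v\approx\nabla_sS+S^2 .$$

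Thus $\nabla_sE\approx-SE-ES-E^2$. In the Frobenius norm, positivity of $S$ gives

$$\partial_s|E|\le|E|^2+P\sqrt D.$$

Since $t^2P\sqrt D\to0$, a continuity argument shows that $E\approx0$ and that $J$ stays invertible up to time $t$.

Finally, $\det d\Psi_s=s^{-n}V(x_s,y)\det J$. By (2.1), its logarithmic derivative is $\approx\operatorname{tr}(Z-S)\approx0$. This proves (5.2).

It follows that $a(x_t,\xi_t)\approx a(\phi_t(y,\Psi_t\xi))$. Next replace $f(y,\xi)$ by $f(y,\Psi_t\xi)\det d\Psi_t$. Since $P\sqrt D\le\sqrt h$, this costs at most

$$P\sqrt D\iint\sup_{|\xi'-\xi|\le\sqrt h}\big(|f|+|\nabla_\xi f|\big)(y,\xi')\,d\xi\,dy\le P\sqrt{D/h}=P\varepsilon .$$

The inequality follows from Sobolev's inequality on balls of radius $\sqrt h$ and admissibility.

The map $\Psi_t$ is uniformly close to the identity on $\{|\xi|\le R+1\}$, so it has degree one over $\{|\xi|\le R\}$. Changing variables gives $\int f\,(a\circ\phi_t)$. Now average over $W$. Bad paths contribute $O(h^\infty)$. ∎

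If $c$ is small and $t\le\eta^{-c}$, then $t\le h^{-\nu}$ and $\mathsf e(t)\le C\eta^c$. Propositions 11 and 12 therefore prove Theorem 1. ∎

## 6. Proof of Theorem 3

Assume now that the curvature is at most $-\kappa^2<0$. We first treat $a\in C_c^\infty(T^*M\setminus0)$ with $\bar a_0=0$. We take $\theta$ supported in $(0,\infty)$.

We will use the following interpolation inequality. If a function is $O(\alpha)$ on a ball of fixed size and its $C^{2k}$ norm is $O(\beta)$, with $\beta\ge\alpha$, then its $C^k$ norm on a smaller ball is $O(\sqrt{\alpha\beta})$.

**Lemma 13.** For $y\in Y$, $t\ge1$ and $G$ Lipschitz on $T_y\tilde M$,

$$\Big|\int G(\xi)\,a(\phi_t(y,\xi))\,d\xi\Big|\le Ce^{-ct}\|G\|_{\rm Lip}.$$

*Proof.* Extend $G$ to nearby fibres using an orthonormal frame. The corresponding integral at $z$ is

$$I(z)=t^{-n}\int G(t^{-1}\exp_z^{-1}x)\,a^\sharp(x,z)\,V(x,z)\,dx .$$

Lemma 4 and (2.2) give $|\nabla I|\le Ct^m\|G\|_{\rm Lip}$. Average $I$ against a bump function of radius $r$ centred at $y$, and apply (S3) on each energy shell. This gives

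$$|I(y)|\le C(rt^m+r^{-n-1}e^{-ct})\|G\|_{\rm Lip}.$$

Take $r=e^{-ct/(n+2)}$. ∎

For $y,y'\in Y$, write $d_y=d(\cdot,y)$ and $j_y=\log(d_y^{n-1}/V(\cdot,y))$. Define three functions of $x$:

$$B=d_y-d_{y'},\qquad\ell=j_{y'}-j_y,\qquad\omega=\exp_y^{-1}x/d_y .$$

**Lemma 14.** Along rays from $y'$, the radial derivatives of $B,\ell,\omega$ are $O(e^{-cr})$ for $r=d_{y'}\ge C$.

*Proof.* By Rauch's theorem, radial projection onto the unit tangent sphere at a point has derivative at most $\kappa/\sinh(\kappa d)$ at distance $d$. Taking the centre at $y$ proves the claim for $\omega$.

Taking the centre at $x$ gives $|\nabla B|\le Ce^{-\kappa r}$. Interpolation with Lemma 4 then gives $|\nabla^2B|\le Ce^{-cr}$.

Finally, $\nabla d_y\cdot\nabla j_y=\Delta d_y$ by (2.1). Hence

$$\partial_r\ell=-\Delta B+\nabla B\cdot\nabla j_y=O(e^{-cr}).\qquad∎$$

**Proposition 15.** For a sufficiently large constant $K$ and $t=K\log(1/h)$, we have $\|1_Y\tilde A_t1_Y\|\le P\varepsilon$.

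*Proof.* By (3.5), it suffices to bound $T^W[\theta^\sharp]^*T^W[a^\sharp]$ for each good path. We choose large constants $K_1,K_2,K$, in this order. Put $t_1=K_1\log(1/h)$, and split $W=W^1+W^2$ with $W^1_s=W_{\min(s,t_1)}$.

*Step 1: removing the noise after $t_1$.* Let $o$ be the centre of $Y$. Consider the region where $|\xi|$ is comparable to $1$ and $|d(x,o)-t|\xi||\le C$. There, let $\hat y(x,\xi)$ be the point at distance $t|\xi|$ from $x$ on the ray from $x$ through $o$. Explicitly,

$$\hat y=\exp_o\Big(\big(d(x,o)-t|\xi|\big)\frac{\exp_o^{-1}x}{d(x,o)}\Big).$$

Let $q(x,\xi)$ be $\Theta_t^{W^2}(x,\hat y(x,\xi))$, multiplied by fixed real cutoffs in $|\xi|$ and in $d(x,o)-t|\xi|$. Choose the cutoffs equal to $1$ at all $(x,t^{-1}\nabla\sigma(x,y))$ with $d(y,Y)\le2$ and $\sigma/t^2$ near $\operatorname{supp}\theta$. By Lemma 4, $q$ is a real symbol with derivatives bounded by $P\sqrt\gamma$.

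For such $(x,y)$ we have $q^\sharp(x,y)=\Theta_t^{W^2}(x,\hat y)$, where $d(x,\hat y)=d(x,y)$ and $d(y,\hat y)\le C$. Comparison with an isosceles triangle in curvature $-\kappa^2$ gives

$$g(s):=F(\Gamma_{y,x}(s/t))-F(\Gamma_{\hat y,x}(s/t))=O(e^{-cs}).$$

Since $g''$ is bounded, $g'$ also decays exponentially. By (3.1),

$$\Theta_t^{W^2}-q^\sharp=\sqrt\gamma\int_{t_1}^tW_s^2\cdot g'(s)\,ds=O(P\sqrt\gamma\,e^{-ct_1}).$$

Choose $K_1$ large. By interpolation, this difference and its first $n+1$ derivatives in $y$ are $O(Ph\sqrt\gamma)$.

The paths $W^1+\lambda W^2$, $0\le\lambda\le1$, are good. Put $T_\lambda=T^{W^1+\lambda W^2}[\theta^\sharp]$. Lemma 5, and Lemma 7 applied to $q/\sqrt\gamma$, give

$$\partial_\lambda T_\lambda=i\operatorname{Op}(q)T_\lambda+O(Ph\gamma).$$

Since $\operatorname{Op}(q)$ is self-adjoint,

$$\partial_\lambda\big(T_\lambda^*\operatorname{Op}(a)T_\lambda\big)=iT_\lambda^*[\operatorname{Op}(a),\operatorname{Op}(q)]T_\lambda+O(Ph\gamma)=O(Ph\gamma).$$

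By Lemma 7 again, we may replace $W$ by $W^1$ at cost $O(P\varepsilon)$.

*Step 2: mixing.* Substitute $x=\exp_{y'}t\xi$. The kernel of $T^{W^1}[\theta^\sharp]^*T^{W^1}[a^\sharp]$ becomes

$$(2\pi h)^{-n}\int G(\xi)\,a(\phi_t(y',\xi))\,d\xi.\tag{6.1}$$

To describe $G$, put

$$\zeta=(|\xi|+B/t)\,\omega,\qquad \vartheta_y(\zeta)=-\sqrt\gamma\int_0^{t_1}F(\exp_ys\zeta)\cdot dW_s.$$

Then

$$G=\Big(\frac{|\zeta|}{|\xi|}\Big)^{\frac{n-1}2}e^{\ell/2}\,\theta\Big(\frac{|\zeta|^2}2\Big)\exp\Big(-\frac ih\Big(|\xi|B+\frac{B^2}{2t}\Big)+i\vartheta_{y'}(\xi)-i\vartheta_y(\zeta)\Big).$$

Here $|\xi|$ is comparable to $1$, and $B,\ell$ are bounded by Lemma 14. Integration by parts in $s$ shows that $\vartheta_y$ has Lipschitz constant at most $C\sqrt\gamma\,h^{-\nu}e^{Ct_1}$ on bounded sets. So the displayed expression, as a function of $(\xi,B,\ell,\omega)$, has Lipschitz norm at most $h^{-C_1}$. The exponent $C_1$ is independent of $K_2$ and $K$.

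Define $G_0$ by replacing $B,\ell,\omega$ with their values at $\exp_{y'}(r_1\xi/|\xi|)$, where $r_1=K_2\log(1/h)$. Provided $t|\xi|\ge r_1$, Lemma 14 gives

$$|G-G_0|\le Ch^{-C_1}e^{-cr_1}\le h^{n+1}$$

for $K_2$ large.

The map $\xi\mapsto\exp_{y'}(r_1\xi/|\xi|)$ has derivative $O(e^{Cr_1})$. Hence $\|G_0\|_{\rm Lip}\le h^{-C_2}$ on the relevant annulus, with $C_2$ independent of $K$. For $K$ large, Lemma 13 shows that (6.1) is $O(h)$, uniformly on $Y\times Y$. The operator norm is therefore $O(h)$ as well. ∎

By Propositions 10 and 15, $\|A_t\|\le\mathsf e(t)$ at $t=K\log(1/h)$. If $\gamma\ge C_0\log\log(1/h)$ with $C_0$ large, this is at most $C\eta^c$. Contractivity extends the bound to all later times. This proves Theorem 3 when $\bar a_0=0$.

For general $a$, apply this to $a-\bar a_0(|\xi|^2/2)$. By (S1), it remains to evolve $\bar a_0(H)$.

The functions $\bar a_\tau$ extend to Schwartz functions on $\mathbb R$ with seminorms polynomially bounded in $1+\tau$. On $[0,\infty)$ they satisfy $|\bar a_\tau|\le C(1+\tau)^{-n/2}$. Since $\sum_j(dF_j\cdot\partial_\xi)^2=\Delta_\xi$, the symbol calculus gives

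$$\mathcal L\,\bar a_\tau(H)=D\,\partial_\tau\bar a_\tau(H)+O(Dh(1+\tau)^{m-1})$$

for some $m$. Therefore

$$\|e^{t\mathcal L}\bar a_0(H)-\bar a_{Dt}(H)\|\le Ch(1+Dt)^m.$$

This is $O(\sqrt h)$ while $Dt\le h^{-1/(2m)}$. At all later times both operators are $O(h^c)$, by contractivity and the decay of $\bar a_\tau$. This completes the proof of Theorem 3. ∎

## 7. Proof of Theorem 2

We need the classical counterpart of Theorem 3.

**Proposition 16.** In negative curvature, let $a\in C_c^\infty(T^*M\setminus0)$ with $\bar a_0=0$. Then $\|e^{tQ}a\|_{L^2}\le h^n$ for $t\ge C\log^3(1/h)$.

*Proof.* We may assume that $a$ is real. Put $g_t=e^{tQ}a$. Unmarked norms in this proof are $L^2$ norms.

The function $g_t$ and its derivatives decay rapidly in $\xi$, locally uniformly in $t$. Indeed, $|\xi_s|$ is distributed as the modulus of a Euclidean Brownian motion, while derivatives of the flow (5.1) grow at most exponentially in $\sup|\xi_s|+\sup|W_s|$. This justifies the integrations by parts below.

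Both $e^{tQ}$ and its adjoint act on functions of $|\xi|$ by the Euclidean heat flow. This has two consequences. First, $g_t$ has mean zero on each energy shell. Second, put $\mu=1+|\xi|^2$. By positivity, $\mu g_t$ is $O(h^\infty)$ in $L^2$ outside a fixed annulus $\{C^{-1}\le|\xi|\le C\}$, for $t\le\log^4(1/h)$.

Let $u=\nabla_\xi g$ and $v=\nabla_xg$ be the vertical and horizontal gradients. Vertical and horizontal derivatives commute, so

$$\partial_tu=Qu+v,\qquad\partial_tv=Qv+O(|\xi|^2|u|).$$

Here $X$ acts by covariant differentiation and is skew-adjoint. For $q=\|u\|^2-\langle u,v\rangle+\|v\|^2$, integration by parts gives

$$\dot q\le-\tfrac D2\big(\|\nabla_\xi u\|^2+\|\nabla_\xi v\|^2\big)-\tfrac12\|v\|^2+C\|\mu u\|^2,$$

$$\partial_t\|\mu g\|^2\le-D\|\mu u\|^2+CD\|\mu g\|^2 .$$

Put $\mathcal E=\|\mu g\|^2+c_1Dq$ with $c_1>0$ small. Then

$$\dot{\mathcal E}\le CD\,\mathcal E-c\big(Dq+D^2\|\Delta_\xi g\|^2\big).\tag{7.1}$$

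Let $L=K\log(1/h)$ with $K$ large, and let $\epsilon_0$ be a small constant. We claim that if $s+2L\le\log^4(1/h)$ and $\mathcal E(s)\ge h^{2n}$, then

$$\mathcal E(s+2L)\le(1-\epsilon_0/L)\,\mathcal E(s).\tag{7.2}$$

Suppose not. Since $DL^2\to0$, (7.1) shows that $\mathcal E$ is comparable to $\mathcal E(s)$ throughout $[s,s+2L]$, and that

$$\int_s^{s+2L}\big(Dq+D^2\|\Delta_\xi g\|^2\big)\,dt\le C\epsilon_0\,\mathcal E(s)/L .$$

Choose $s'\in[s+L,s+2L]$ with $Dq(s')\le C\epsilon_0\mathcal E(s)/L^2$. The localization in $|\xi|$ then gives $\|g_{s'}\|^2\ge c\,\mathcal E(s)$. By Duhamel's formula and Cauchy–Schwarz,

$$\|g_{s'}-g_s\circ\phi_{s'-s}\|\le\int_s^{s'}D\|\Delta_\xi g\|\,dt\le C\sqrt{\epsilon_0\mathcal E(s)} .$$

For small $\epsilon_0$, it follows that $\langle g_s\circ\phi_{s'-s},g_{s'}\rangle\ge c\,\mathcal E(s)$.

On the other hand, $\|g\|_{H^1}^2\le C\mathcal E/D$. Apply the $H^1$ form of (S3) on each shell of the annulus. This bounds the same inner product by

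$$Ce^{-cL}D^{-1}\mathcal E(s)+O(h^\infty).$$

Since $D\ge h^2$, we have a contradiction for large $K$. This proves (7.2).

Iterating (7.2) gives $\mathcal E\le h^{2n}$ at some time $O(L^2\log(1/h))$. Contractivity on $L^2$ finishes the proof. ∎

*Proof of Theorem 2.* For $C_0$ large, Theorem 1 covers $t\le\log^4(1/h)$. For later times, Theorem 3 gives

$$\operatorname{Tr}(\rho A_t)=\operatorname{Tr}(\rho\,\bar a_{Dt}(H))+O(\eta^c).$$

Admissibility and Sobolev's inequality give $\|f\|_{L^2}\le Ch^{-n/2}$. Applying Proposition 16 to $a-\bar a_0(|\xi|^2/2)$, we obtain

$$\int f\,e^{tQ}a=\int f\,\bar a_{Dt}(|\xi|^2/2)+O(h^{n/2}).$$

By (S1) and (2.3), the two main terms differ by $O(\sqrt h+h(1+Dt)^m)$. Each of them is also $O((1+Dt)^{-n/2})$. The smaller of these two bounds is $O(h^c)$, uniformly in $t$. ∎
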